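# The colored Jones polynomials detect the unlink

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a link with the colored Jones polynomials of an unlink is an unlink. More generally, the SU(2) quantum invariants recognize the solid torus among irreducible 3-manifolds. We also prove that the Turaev–Viro invariants of every cusped hyperbolic 3-manifold grow exponentially along a sequence of roots of unity. Hence every pseudo-Anosov map of a surface with boundary has infinite order in the quantum representations at a set of levels of positive lower density. All these results follow from one inequality for state sums on triangulations with non-negative angles.

## 1. Introduction

Let $RT$ be the SU(2) TQFT of [BHMV] at a primitive $4r$-th root of unity $A$. Let $J_L$ denote the colored Jones polynomials of a zero-framed link $L$, normalized so that the unknot with the $k$-dimensional color has value $[k]$. All 3-manifolds are compact, connected and oriented.

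**Theorem A.** *Let $Y$ be an irreducible 3-manifold whose boundary is identified with that of a solid torus $Y_0$. Suppose that, for all large $r$ and all $A$, the vector $RT(Y)$ is a scalar multiple of $RT(Y_0)$. Then $Y$ is a solid torus.*

**Corollary B.** *Let $L=K\cup L'$ be a link in $S^3$, where $K$ is a knot. If $J_L(k,\mathbf k')=[k]\,J_{L'}(\mathbf k')$ for all colors, then $K$ is an unknot split from $L'$. In particular, the colored Jones polynomials detect the unknot and every unlink, and so do the finite type invariants.*

**Theorem C.** *Let $M$ have cusped hyperbolic interior of finite volume. There are constants $d,C$ such that for every large odd $N$, some $r\in\{2+4jN:1\le j\le d\}$ satisfies*
$$|TV_r(M;e^{\pi iN/r})|\ \ge\ N^{-C}e^{N\operatorname{Vol}(M)/2\pi}.$$

**Corollary D.** *Let $\phi$ be a pseudo-Anosov mapping class of a surface with non-empty boundary. For a set of $r$ of positive lower density, there is a boundary coloring for which $\phi$ has infinite order in the projective SU(2) quantum representation.*

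### Previous results

Unknot detection by the colored Jones polynomials is a well-known consequence of the volume conjecture [MM]. It was known, for example, for knots with non-trivial Alexander polynomial [BG] and for knots with at most 24 crossings [TS].

A recent preprint [CC] claims that the ordinary Jones polynomial detects the unknot. We do not use it. It would give the one-component case of Corollary B, but the corresponding statement is false for links with any larger number of components [EKT].

Exponential growth of Turaev–Viro invariants was known for special families. These include fundamental shadow link complements and their long fillings [DKY, BDKY, Sh, MWYY].

The conjecture of Andersen, Masbaum and Ueno [AMU] predicts infinite order for all large $r$. It is known for the four-holed sphere and the one-holed torus [AMU, Sa], and for certain families [MS, DK]. At prime levels it is known for the derived subgroup of the Johnson kernel [D].

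Theorem C and Corollary D apply to all cusped manifolds and to all pseudo-Anosov maps of surfaces with boundary. They do not prove the Chen–Yang volume conjecture, which concerns the root $e^{2\pi i/r}$, or the full conjecture of [AMU].

### Method

Baseilhac and Benedetti [BB] identify a root-of-unity state sum on a taut layered triangulation with a composite of operators from quantum Teichmüller theory. They do so one tetrahedron at a time, using the difference equation of the quantum dilogarithm. We study another root-of-unity state sum, the Turaev–Viro sum. Its counterpart in quantum Teichmüller theory is the $b$-$6j$ symbol [TeV, NT], whose dilogarithms satisfy *two* difference equations.

The first equation expresses the state sum through an integral $G$ at $b^2=r/N$. The second reduces this expression to finitely many integrals, with coefficients that do not change under $b^2\mapsto b^2+4$. These integrals are meromorphic near $b^2=4,8,\dots$, and the angles make them small as $b\to0$. Linear algebra then writes the state sum at $r=2$ as a combination, with small coefficients, of the state sums at $r=2+4jN$. So one of the latter is large.

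The link between state integrals at rational $b^2$ and sums at roots of unity comes from [GK, GZ]. Kernels like ours appear in [GGMW]. Bounding state integrals by angle structures comes from [AK, LMSWY1, LMSWY2].

## 2. The main inequality

Let $\partial M$ be a non-empty union of tori. Fix an ideal triangulation of $M$ with $n$ tetrahedra. It has $n$ edges and $2n$ faces. The edges of a face or tetrahedron are always listed with multiplicity.

Let $r\ge2$ and let $N$ be coprime to $2r$. Put $\{k\}=2\sin(\pi kN/r)$ and $\{k\}!=\{1\}\cdots\{k\}$. A coloring $c$ of the edges by $0,\dots,r-2$ is *admissible* if the colors $i,j,k$ of each face have an integer half-sum $s$ with $\max(i,j,k)\le s\le r-2$.

In a tetrahedron, let $T_1,\dots,T_4$ be the half-sums over the faces, and $U_1,U_2,U_3$ the half-sums over the quadrilaterals. For admissible $c$ we have $0\le U_j-T_i\le r-2$. Define
$$\mathrm{wt}(c)=\prod_{\rm edges}(-1)^{c_e}\{c_e+1\}\prod_{\rm faces}\frac{(-1)^s\{s-i\}!\{s-j\}!\{s-k\}!}{\{s+1\}!}\prod_{\rm tetrahedra}\ \sum_{z=\max T_i}^{\min U_j}\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{U_j-z\}!}.\tag{1}$$
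Then $\sum_c\mathrm{wt}(c)=TV_r(M;e^{\pi iN/r})$. This is the definition in [DKY, §2.2], after cancelling the edge factorials and the powers of $\{1\}$.

Fix an edge $e_0$ and a real number $\mu$, and put
$$Z_\mu(r,N)=\sum_{c\text{ admissible}}\mathrm{wt}(c)\,e^{\mu(c_{e_0}+1)N/r}.$$
For $r=2$ only the zero coloring occurs, so $Z_\mu(2,N)=e^{\mu N/2}$.

A *semi-angle structure* assigns angles $\theta_1,\theta_2,\theta_3\ge0$ with sum $\pi$ to the three pairs of opposite edges of each tetrahedron, so that the angles around each edge sum to $2\pi$. Let $\Lambda(x)=-\int_0^x\log|2\sin t|\,dt$ and $v(\alpha,\beta,\gamma)=\Lambda(\alpha)+\Lambda(\beta)+\Lambda(\gamma)$. The *volume* of the structure is $V=\sum v(\theta_1,\theta_2,\theta_3)\ge0$.

**Theorem 1.** *Suppose the triangulation has a semi-angle structure of volume $V$. For each $e_0$ and $\mu$ there are $d,C$ such that, for all large odd $N$,*
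$$\max_{1\le j\le d}|Z_\mu(2+4jN,N)|\ \ge\ N^{-C}\exp\Big(\frac{NV}{2\pi}+\frac{N\mu}2\Big).$$

Sections 3–7 prove this theorem. Section 8 deduces the results of the introduction.

## 3. Special functions

Let $\operatorname{Re}b>0$ and $Q=b+b^{-1}$. The double sine function is defined for $0<\operatorname{Re}w<\operatorname{Re}Q$ by
$$\log S(w)=\int_0^\infty\Big(\frac{\sinh((Q/2-w)t)}{2\sinh(bt/2)\sinh(t/2b)}-\frac{Q-2w}{t}\Big)\frac{dt}t.\tag{2}$$
We use the following standard facts [Ru, Ra].

**(S1)** $S$ is meromorphic, $S(w)S(Q-w)=1$, and $S(w+b^{\pm1})=2\sin(\pi b^{\pm1}w)S(w)$.

**(S2)** The poles of $S$ are $-kb-l/b$ and its zeros are $Q+kb+l/b$, for integers $k,l\ge0$. The multiplicity is the number of such representations. Near $0$, $S(w)\sim1/(2\pi w)$.

**(S3)** $|S(w)|\asymp\exp\big(\pi\operatorname{Re}(w-Q/2)\,|\operatorname{Im}w|\big)$ on closed substrips of $0<\operatorname{Re}w<\operatorname{Re}Q$, locally uniformly in $b$.

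Label the edges of a tetrahedron by complex numbers $a_1,\dots,a_6$, with $a_j$ opposite to $a_{j+3}$. Let $t_1,\dots,t_4$ be the sums over the faces. For $j\le3$ let $u_j$ be the sum of the four labels other than $a_j,a_{j+3}$, and let $u_4=2Q$. Note that $u_1+u_2+u_3=\sum t_i$. Put
$$W(a)=\int\prod_{i=1}^4S(\zeta-t_i)S(u_i-\zeta)\,d\zeta.$$
The upward contour separates the *left poles* $t_i-kb-l/b$ from the *right poles* $u_j+kb+l/b$. For real $b$ the integrand decays like $e^{-2\pi Q|\operatorname{Im}\zeta|}$, and deforming the contour makes $W$ meromorphic on $\mathbb C^6$.

For a face with labels $a,a',a''$ put
$$\Delta^{-1}=S(2Q-a-a'-a'')\,S(a+a'-a'')\,S(a-a'+a'')\,S(-a+a'+a'').$$
We need the reflection symmetry of the $b$-$6j$ symbol [TeV; see also LMSWY1].

**(R)** The square of the $b$-$6j$ symbol, $W(a)^2\prod_{\text{4 faces}}\Delta$, is invariant under each substitution $a_i\mapsto Q-a_i$.

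## 4. The state sum as a lattice sum

Take a variable $x_e$ for each edge and a variable $m_\sigma$ for each face, and write $z=(x,m)\in\mathbb C^{3n}$. Take parameters
$$p=(y,\nu,\lambda_1,\lambda_2,\lambda_3,\lambda_4)\in\mathbb C^{3n}\times\mathbb C^5.$$
Put $a_e=(Q-x_e)/2+\nu$ and $\Theta(a)=\prod_{\rm faces}\Delta\prod_{\rm tetrahedra}W$. Define
$$f(z)=e^{\mu x_{e_0}/b}\,\Theta(a)\prod_eS(\lambda_1+x_e)S(\lambda_2-x_e)\prod_\sigma\Big[S(\lambda_3+m_\sigma)S(\lambda_4-m_\sigma)\prod_{e\subset\sigma}\sin(\pi m_\sigma x_e)\Big].$$
When $b^2=r/N$, put
$$\Phi(p,b)=\sum_{k\in\{0,\dots,r-1\}^{3n}}f(y+k/b).$$

We evaluate $\Phi$ along the curve $p(\varepsilon,b)$ given by
$$b\,p(\varepsilon,b)=\big(0,\ -\tfrac12b^2+\varepsilon,\ 1+2b^2+\varepsilon,\ 1+\varepsilon,\ 0,\ b^2\big)+\varepsilon^Hp'.\tag{3}$$
Here $H\ge2$ is an integer and $p'$ is a generic vector of norm at most $1$. For now we require only that the $\lambda_3$-coordinate of $p'$ is not the negative of any of its $y$-coordinates.

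**Lemma 2.** *There are $H$ and $C_0\ne0$, depending only on the triangulation, with the following property. If $b^2=r/N$, with $r\ge2$ and $N\ge3$ coprime to $2r$, then as $\varepsilon\to0$,*
$$\Phi(p(\varepsilon,b),b)=C_0\,(b/\varepsilon)^n\,r^{2n}\big(Z_\mu(r,N)+O(\varepsilon)\big).$$

The degeneration of $b$-$6j$ symbols to quantum $6j$-symbols is known; see [PSS]. We need it at rational $b^2$, so we give a proof.

*Proof.* Write $\eta=\varepsilon/b$. At a lattice point,
$$x_e=(c_e+1)/b+O(\varepsilon^H),\qquad a_e=-c_e/(2b)+\eta+O(\varepsilon^H),\qquad -1\le c_e\le r-2.$$

*The sums over the face variables.* By (S1), $S(m)S(b-m)=1/(2\sin(\pi m/b))$. Both factors are finite and non-zero at $m=k/b$ for $1\le k<r$. The term $k=0$ is $O(\varepsilon^{-H}\varepsilon^{3H})$. So the sum of the bracket in $f$ over $m_\sigma$ is
$$\sum_{k=1}^{r-1}\frac{\prod_{e\subset\sigma}\sin(\pi k(c_e+1)N/r)}{2\sin(\pi kN/r)}+O(\varepsilon^H).$$
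Multiplication by $N$ permutes $1,\dots,r-1$ up to sign modulo $2r$, so this sum does not depend on $N$. By the Verlinde formula it is $r/4$ if $\sigma$ is admissible, and $0$ otherwise.

*Admissible colorings.* From (S1) and (S2), as $\xi\to0$,
$$S(-k/b+\xi)=\frac1{2\pi\xi}\Big(\frac{(-1)^k}{\{k\}!}+O(\xi)\Big)\qquad(0\le k<r),$$
$$S(2Q+k/b+\xi)=4\pi\sin(\pi b^2)\,\xi\,\big(\{k+1\}!+O(\xi)\big)\qquad(k\ge0).$$
We ignore non-zero absolute constants. The leading term of $S(\lambda_1+x_e)S(\lambda_2-x_e)$ is then $\sin(\pi b^2)$ times the edge factor in (1). The leading term of $\Delta$ is $\eta^2/\sin(\pi b^2)$ times the face factor.

In $W$, the left poles are displaced from their positions at $\varepsilon=0$ by $3\eta+O(\varepsilon^2)$. The right poles are displaced by $4\eta+O(\varepsilon^2)$, or not at all in the case of $u_4$. So $W$ is a holomorphic function of $\varepsilon$ plus integrals over the circles $|\zeta-\zeta_0-3\eta|=|\eta|/2$. Here $\zeta_0$ runs over the points where left and right poles collide at $\varepsilon=0$.

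A collision requires $U_j-T_i=kb^2+l$ with $k,l\ge0$. Then $N$ divides $k$, and $U_j-T_i<r$ forces $k=0$. So $\zeta_0=-z/b$ for an integer $z$ with $T_i\le z\le U_j$ for some $i,j$. At such a point $S(2Q-\zeta)$ vanishes, and each of the other seven factors has at most a simple pole. The circle therefore contributes $O(\eta^{-4})$ unless all seven have poles, which means $\max T_i\le z\le\min U_j$.

In that case substitute $\zeta=-z/b+\eta\xi$. The term of order $\eta^{-5}$ is $\eta^{-5}\sin(\pi b^2)$ times the $z$-th summand in (1), times
$$\operatorname*{Res}_{\xi=3}\frac{\xi}{(\xi-3)^4(4-\xi)^3}=36\ne0.$$
Now multiply over the $n$ edges, $2n$ faces and $n$ tetrahedra. The factors $\sin(\pi b^2)$ cancel, and the power of $\eta$ is $4n-5n=-n$. This gives the stated main term.

*Other colorings.* All arguments of $S$ in the edge factors, in $\Delta$, and at the collision points of $W$ are $O(r/b)$, with an absolute constant. Two representations of a number as $kb+l/b$ differ by a multiple of $(N,-r)$. So the zeros and poles involved have absolutely bounded multiplicity.

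The same circles now show that $\Theta$ times the edge factors is $O(\varepsilon^{-H_0})$, where $H_0$ depends only on $n$. A non-admissible face supplies a factor $O(\varepsilon^H)$. Take $H\ge H_0+2$. ∎

## 5. A discrete primitive of $f$

Define
$$G(p,b)=\int_{(i\mathbb R)^{3n}}f(z)\prod_{j=1}^{3n}\frac{b\,dz_j}{e^{2\pi ib(z_j-y_j)}-1}.\tag{4}$$
Write out the integrals $W$, with contours $\operatorname{Re}\zeta=\frac74\operatorname{Re}Q$. Then $G=\int I(\xi;p)\,d\xi$, where $\xi=(z,\zeta)$ has $4n$ coordinates.

Let $p_*(b)$ be the point with $y_j=1/(2b)$, $\nu=0$ and $\lambda_i=Q/4$. For small $\delta>0$ put
$$\Omega=\Big\{b\neq0:|\arg b|<\frac{\delta}{1+|\mu|}\Big\},\qquad\mathcal D_b(\delta)=\big\{p:\|\operatorname{Re}(p-p_*(b))\|_\infty<\delta\operatorname{Re}b^{-1}\big\}.$$
Let $b\in\Omega$ and $p\in\mathcal D_b(\delta)$, and allow each contour to move horizontally by up to $\delta\operatorname{Re}b^{-1}$. By (S3):

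- Each pair $S(\lambda_i+z_j)S(\lambda_{i+1}-z_j)$ decays like $\exp(-(\pi/2-O(\delta))\operatorname{Re}Q\,|\operatorname{Im}z_j|)$.
- The factors $\Delta$, the sines and $e^{\mu x_{e_0}/b}$ grow at most like $\exp(O(\delta)\operatorname{Re}Q\,\|\operatorname{Im}z\|)$.
- All other factors are bounded, and $S(2Q-\zeta)$ decays exponentially in $\zeta$.

Fix $\delta$ so small that $I$ decays exponentially. Then $G$ is holomorphic for $b\in\Omega$ and $p\in\mathcal D_b(\delta)$.

Put $\tilde q=e^{\pi ib^2/2}$ and $P_i=e^{\pi ibp_i}$. Let $R$ be the ring of complex Laurent polynomials in $\tilde q$ and the $P_i$, and let $\mathbf e_i$ be the coordinate vectors.

**Proposition 3.** *The function $G$ extends meromorphically to $\mathbb C^{3n+5}\times\Omega$, and its polar set contains no slice $b=\mathrm{const}$. There is an integer $\ell\ge1$ such that, for each $i$,*
$$\sum_{l=0}^{\ell}B_{i,l}(\tilde q,P)\,G(p+lb\mathbf e_i,b)=0,\tag{5}$$
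*with $B_{i,l}\in R$ not all zero.*

*Proof. Step 1: a relation for the integrand.* We use the counting argument of Wilf and Zeilberger [WZ]. Expand the sines $\sin(\pi m_\sigma x_e)$ into exponentials, so that $I$ is a finite sum of terms $I_\kappa$. For $0\le l\le\ell$ and $k\in\{0,\dots,\ell\}^{4n}$, consider the ratios
$$I_\kappa(\xi+2bk;\,p+lb\mathbf e_i)\,/\,I_\kappa(\xi;p).$$
Every argument of $S$ moves by an integer multiple of $b$, and this integer is $O(\ell)$. By (S1), the ratios are rational functions over $R$ in the $4n$ variables $e^{\pi ib\xi_j/2}$. They have a common denominator for which all numerators are Laurent polynomials of degree $O(\ell)$.

So it suffices to solve $O(\ell^{4n})$ homogeneous linear equations over $R$ in $(\ell+1)^{4n+1}$ unknowns $\beta_{l,k}$ to obtain
$$\sum_{l,k}\beta_{l,k}\,I(\xi+2bk;\,p+lb\mathbf e_i)=0.\tag{6}$$
For large $\ell$ there is a non-zero solution in $R$.

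*Step 2: integration.* Choose a multi-index $\gamma$ of least total degree such that some $B_{i,l}:=\sum_k\beta_{l,k}k^\gamma$ is non-zero. Suppose $|b|^2<\delta/(2\ell)$ and $p\in\mathcal D_b(\delta/2)$. Since $\operatorname{Re}b=|b|^2\operatorname{Re}b^{-1}$, all the shifts in (6) stay in the region of convergence.

Multiply (6) by $\xi^\gamma$, integrate, and shift each contour back. This replaces $\xi^\gamma$ by $(\xi-2bk)^\gamma$. By the minimality of $\gamma$, only the term $(-2bk)^\gamma$ survives the sum over $k$. This proves (5) for these $b$ and $p$.

*Step 3: continuation.* For such small $b$, solve (5) for its first or last non-zero term. Doing so repeatedly, one coordinate at a time, extends $G$ meromorphically to all $p$.

Now $G$ is meromorphic on a domain that contains a neighborhood of the graph of $p_*$ over $\Omega$. This domain also contains $\mathbb C^{3n+5}\times\Omega_0$ for a non-empty open set $\Omega_0\subset\Omega$. By Hartogs' lemma, applied to power series in $p-p_*(b)$, every holomorphic function on this domain extends to $\mathbb C^{3n+5}\times\Omega$. A meromorphic function on any domain in $\mathbb C^k$ is a quotient of two holomorphic functions [KS]. So $G$ extends, and (5) persists.

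Finally, $G$ is holomorphic near $(p_*(b),b)$ for every $b$, so no slice is polar. ∎

**Lemma 4.** *If $b^2=r/N$, then*
$$\Phi(p,b)=\sum_{\chi\in\{0,1\}^{3n}}(-1)^{3n-|\chi|}\,G(p+Nb\chi,b),\tag{7}$$
*where $\chi$ shifts the $y$-coordinates.*

*Proof.* Keep $\nu$ and the $\lambda_i$ near their values at $p_*$. Moving the contours continues $G$ holomorphically to $-\delta/b<\operatorname{Re}y_j<(1+\delta)/b$.

The kernel in (4) has period $1/b$ and residue $1/(2\pi i)$. So for $|\operatorname{Re}y_j|<\delta/b$, all the values $G(p+\chi/b,b)$ are integrals of the same function. The $j$-th contour is $\operatorname{Re}z_j=\delta/b$ if $\chi_j=1$, and $\operatorname{Re}z_j=-\delta/b$ if $\chi_j=0$. Cauchy's formula gives
$$\sum_\chi(-1)^{3n-|\chi|}G(p+\chi/b,b)=f(y).$$
This identity extends meromorphically to all $p$. Sum it over the lattice box. The sum telescopes, and $r/b=Nb$. ∎

## 6. Estimates for small $b$

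In this section $b>0$ is small. For $w\in\mathbb C$ write $\hat w=b\operatorname{Im}w$. For $0\le s\le\frac12$ put
$$h(s,Y)=-\int_s^{1/2}\log|2\sin\pi(t+iY)|\,dt.$$
In particular, $h(\frac12,Y)=0$ and $h(0,Y)=-\pi|Y|/2$.

**Lemma 5.** *Suppose $\operatorname{Re}w\ge b/2$ and $|\operatorname{Re}w-s/b|\le C_1b$. Then*
$$\log|S(w)|=b^{-2}h(s,\hat w)+O(|\log b|+|\hat w|),$$
*with a constant depending only on $C_1$.*

*Proof.* First let $\operatorname{Re}w=Q/2-\beta b$ with $|\beta|\le1$. Substituting $t=bx$ in (2) gives
$$\log|S(w)|=\int_0^\infty\frac{\psi(x)\cos(\hat wx)-\psi(0)}{x^2}\,dx,\qquad\psi(x)=\frac{x\sinh(\beta b^2x)}{2\sinh(b^2x/2)\sinh(x/2)}.$$
The function $\psi$ is bounded and $\psi(x)-\psi(0)=O(x^2)$, uniformly in $b$ and $\beta$. So the integral is $O(1+|\hat w|)$.

In general, move $w$ into this strip in steps of size $b$, using (S1). This produces a Riemann sum of mesh $b^2$ for $\log|2\sin\pi(t+i\hat w)|$, with sample points in $[b^2/2,\frac23]$. This function is monotone on each side of $t=\frac12$, and it is $O(1+|\log t|+|\hat w|)$. Comparing the sum with the integral gives the result. ∎

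**Lemma 6.** *If $\alpha,\beta,\gamma\ge0$ have sum $\pi$, then for all real $Y$,*
$$h\Big(\frac{\alpha}{2\pi},Y\Big)\le\frac{\beta-\gamma}2\,Y-\frac{v(\alpha,\beta,\gamma)}{2\pi}.$$
*In particular, $h(\alpha/2\pi,Y)\le-(\pi-\alpha)|Y|/2$.*

*Proof.* By continuity we may assume that all three angles are positive. The Cauchy–Riemann equations give
$$\partial_Yh=-\arctan\big(\cot(\alpha/2)\tanh\pi Y\big),$$
so $h$ is concave in $Y$. Put $\psi=(\gamma-\beta)/2$. The maximum of $h+\psi Y$ occurs at $Y_*=\frac1{2\pi}\log(\sin\gamma/\sin\beta)$.

For fixed $\alpha$, the derivative of this maximum with respect to $\psi$ is $Y_*$. This is also the derivative of $-v/2\pi$. At $\psi=0$ both functions equal $-\Lambda(\alpha/2)/\pi$, by the duplication formula for $\Lambda$. So they are equal. ∎

**Lemma 7.** *Let $\theta_1,\theta_2,\theta_3\ge0$ have sum $\pi$. There is $\omega\in[0,\min\theta_j]$ with*
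$$\sum_{j=1}^3v(\omega,\theta_j-\omega,\pi-\theta_j)=2v(\theta_1,\theta_2,\theta_3).$$

*Proof.* If some $\theta_j=0$, take $\omega=0$; both sides vanish. Otherwise take the Brocard angle, defined by $\cot\omega=\sum\cot\theta_j$. It satisfies
$$\frac{\sin(\theta_j-\omega)}{\sin\omega}=\frac{\sin^3\theta_j}{\sin\theta_1\sin\theta_2\sin\theta_3}.$$
The difference of the two sides of the lemma is $3\Lambda(\omega)+\sum\Lambda(\theta_j-\omega)-3\sum\Lambda(\theta_j)$. By the displayed identity, its partial derivative in $\omega$ vanishes, and its partial derivative in $\theta_j$ is independent of $j$. So it is constant on $\sum\theta_j=\pi$. It tends to $0$ as $\theta_3\to0$. ∎

**Lemma 8.** *Let $\theta_1,\theta_2,\theta_3$ be as above and put $\theta_{j+3}=\theta_j$. If $|\operatorname{Re}a_i-Q/2|\le C_1b$ for all $i$, then*
$$|W(a)|\le b^{-C}\exp\Big(-\frac{v(\theta)}{\pi b^2}-\sum_{i=1}^6\Big(\frac{\theta_i}{b^2}-C\Big)|\hat a_i|\Big),$$
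*where $C$ depends only on $C_1$.*

*Proof.* Write $\|\hat a\|=\sum|\hat a_i|$. Lemma 5 with $s=\frac12$ gives
$$\log|\Delta|=O(|\log b|+\|\hat a\|).\tag{8}$$
By (R), we may therefore assume that all $\hat a_i\ge0$.

Take $\omega$ from Lemma 7, and use the contour $\operatorname{Re}\zeta=2Q-\omega/(2\pi b)-(4C_1+1)b$. Lemma 5 applies to all eight factors. Apply Lemma 6 with the following triples, where $v_j$ is the volume of the triple in the last row.

| Factor | $(\alpha,\beta,\gamma)$ | Upper bound for $h$ |
|---|---|---|
| $S(\zeta-t_i)$ | $(\pi-\omega,\,0,\,\omega)$ | $-\frac\omega2(\hat\zeta-\hat t_i)$ |
| $S(2Q-\zeta)$ | $(\omega,\,\pi-\omega,\,0)$ | $-\frac{\pi-\omega}2\hat\zeta$ |
| $S(u_j-\zeta)$, $j\le3$ | $(\omega,\,\theta_j-\omega,\,\pi-\theta_j)$ | $-(\frac{\pi+\omega}2-\theta_j)(\hat u_j-\hat\zeta)-\frac{v_j}{2\pi}$ |

Add the eight bounds. The coefficient of $\hat\zeta$ is
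$$-2\omega-\tfrac12(\pi-\omega)+\tfrac32(\pi+\omega)-\pi=0.$$
Since $\sum\hat t_i=\sum_{j\le3}\hat u_j$ and $\sum v_j=2v(\theta)$, what remains is
$$-\sum_{j\le3}\Big(\frac\pi2-\theta_j\Big)\hat u_j-\frac{v(\theta)}\pi=-\sum_{i=1}^6\theta_i\hat a_i-\frac{v(\theta)}\pi.$$
This gives the required bound for the part of the integral with $|\hat\zeta|\le C_2(1+\|\hat a\|)$, for any fixed $C_2$.

By the last assertion of Lemma 6, the sum of the eight functions $h$ is also at most $-2\pi|\hat\zeta|+O(\|\hat a\|)$. For large $C_2$, this bounds the rest of the integral. ∎

**Proposition 9.** *There are a box $\mathcal B=k^0+\{0,\dots,\ell-1\}^{3n+5}\subset\mathbb Z^{3n+5}$ and a constant $C$ with the following property. For small $b>0$, $k\in\mathcal B$ and $|\varepsilon|\le b^2/8$, the function $G(\cdot,b)$ is holomorphic near $p(\varepsilon,b)+bk$, and*
$$|G(p(\varepsilon,b)+bk,\,b)|\le b^{-C}e^{-V/(\pi b^2)}.$$

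*Proof.* Let $k^0$ have entry $1$ in the coordinates $y_j,\lambda_3,\lambda_4$, entry $0$ in the coordinate $\nu$, and entry $-\ell-3-\kappa$ in the coordinates $\lambda_1,\lambda_2$. The positive integer $\kappa$ is chosen below. At the points in question, all imaginary parts are $O(b)$, and:

- $\operatorname{Re}y_j$, $\operatorname{Re}\lambda_3$ and $\operatorname{Re}\lambda_4$ lie in $[b/2,(\ell+2)b]$;
- $|\operatorname{Re}\nu|<(\ell+1)b$;
- $\operatorname{Re}\lambda_i+\kappa b$ lies in $[b^{-1}-(\ell+4)b,\ b^{-1}-b]$ for $i=1,2$.

We estimate (4) on $(i\mathbb R)^{3n}$. The angles around each edge sum to $2\pi$, and $|\hat a_e|=|\hat x_e|/2+O(b^2)$. So Lemma 8 and (8) give
$$|\Theta|\le b^{-C}\exp\Big(-\frac V{\pi b^2}-\Big(\frac\pi{b^2}-C_3\Big)\sum_e|\hat x_e|\Big),\tag{9}$$
with $C_3$ independent of $\kappa$.

Let $w$ be $\lambda_1+x_e$ or $\lambda_2-x_e$. Apply Lemma 5 with $s=0$ to $Q-w-\kappa b$. By (S1) this gives
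$$|S(w+\kappa b)|\le b^{-C}\exp\big((\pi/(2b^2)+C_4)|\hat x_e|\big),$$
with $C_4$ independent of $\kappa$. Passing from $S(w+\kappa b)$ to $S(w)$ divides by $\kappa$ sines. Each has modulus at least a constant times $b^2e^{\pi|\hat x_e|}$. Hence
$$|S(\lambda_1+x_e)S(\lambda_2-x_e)|\le b^{-C}\exp\big((\pi/b^2+2C_4-2\pi\kappa)|\hat x_e|\big).$$
Choose $\kappa$ with $2\pi\kappa\ge C_3+2C_4+1$.

By Lemma 5, $|S(\lambda_3+m_\sigma)S(\lambda_4-m_\sigma)|\le b^{-C}e^{-|\hat m_\sigma|}$. On the contour, the factors $\sin(\pi m_\sigma x_e)$ and $e^{\mu x_{e_0}/b}$ have modulus at most $1$, and each kernel is $O(1/b)$. So the integrand is at most $b^{-C}e^{-V/(\pi b^2)}e^{-\sum|\hat z_j|}$, which gives the bound.

It remains to check that the integral represents $G$ at these points. By Lemma 8, (8) and (S3), it converges locally uniformly on the convex set
$$0<\operatorname{Re}y_j<b^{-1},\quad|\operatorname{Re}\nu|<(\ell+1)b,\quad0<\operatorname{Re}\lambda_{1,2}<b^{-1}-\kappa b,\quad0<\operatorname{Re}\lambda_{3,4}<Q/2.$$
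This set contains both our points and $p_*(b)$. ∎

## 7. Proof of Theorem 1

Write $\tau=b^2$. As $b$ ranges over $\Omega$, $\tau$ ranges over a sector $\Omega'$ around the positive axis. This sector is mapped into itself by $\tau\mapsto\tau+4$.

For odd $N$ and $j\ge0$, put $r_j=2+4jN$ and $b_j^2=r_j/N=2/N+4j$. At every $b_j$ we have $\tilde q=e^{\pi i/N}$.

**Step 1: reduction to the box.** For large $N$, none of the recurrences (5) becomes trivial at $\tilde q=e^{\pi i/N}$. Using them one coordinate at a time, we can express every $G(p+bk,b)$ with $k\in\mathbb Z^{3n+5}$ through those with $k\in\mathcal B$. The coefficients are rational functions of $P$. Applying this to (7) gives
$$\Phi(p,b_j)=\sum_{k\in\mathcal B}\rho_{N,k}(P)\,G(p+b_jk,b_j),\tag{10}$$
where the rational functions $\rho_{N,k}$ **do not depend on $j$**. By (3), the value of $P$ at $p(\varepsilon,b_j)$ does not depend on $j$ either.

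Choose $p'$ so that, for all $N$ and $j$, the curve $p(\cdot,b_j)$ is not contained in the polar set of any function in (10). Setting $\varepsilon=1$ shows that it suffices to avoid countably many proper analytic subsets.

Define a vector of meromorphic functions on $\mathbb C\times\Omega'$, and its translates, by
$$\mathbf g_0(\varepsilon,\tau)=\big(G(p(\varepsilon,b)+bk,b)\big)_{k\in\mathcal B},\qquad\mathbf g_j(\varepsilon,\tau)=\mathbf g_0(\varepsilon,\tau+4j).$$
Then (10) reads
$$\Phi(p(\varepsilon,b_j),b_j)=\boldsymbol\rho_N(\varepsilon)\cdot\mathbf g_j(\varepsilon,2/N)\qquad(j\ge0).\tag{11}$$

For large $N$, the vector $\mathbf g_0$ is holomorphic in both variables near $(0,2/N)$. Indeed, a polar curve through this point cannot be the slice $\tau=2/N$. It would therefore produce poles near $\varepsilon=0$ on generic nearby real slices, contradicting Proposition 9.

**Step 2: a linear relation.** Let $\mathcal O$ be the ring of meromorphic functions on $\mathbb C\times\Omega'$ that have order at least $0$ along $\varepsilon=0$. This is a discrete valuation ring, and the shift $\tau\mapsto\tau+4$ preserves orders. So all the $\mathbf g_j$ lie in one finitely generated $\mathcal O$-module. Hence, for some $d$, the vector $\mathbf g_d$ lies in the $\mathcal O$-span of $\mathbf g_0,\dots,\mathbf g_{d-1}$.

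Let $s$ be the rank of this span. It is positive, by (11) and Lemma 2 at $r=2$. For a list of vectors, let $o(\cdot)$ be the least order of an $s\times s$ minor. This depends only on the $\mathcal O$-span of the list. Using the shift, we get
$$o(\mathbf g_1,\dots,\mathbf g_d)=o(\mathbf g_0,\dots,\mathbf g_{d-1})=o(\mathbf g_0,\dots,\mathbf g_d).$$
Choose a minor of $(\mathbf g_1,\dots,\mathbf g_d)$ of this least order. Cramer's rule, with this minor as denominator, gives
$$\mathbf g_0=\sum_{j=1}^d\gamma_j\,\mathbf g_j,\qquad\gamma_j\in\mathcal O.\tag{12}$$

**Step 3: the coefficients are small.** Expand the numerators in Cramer's rule along the column $\mathbf g_0$. This gives
$$\gamma_j=\sum_{k\in\mathcal B}E_{jk}\,g_{0,k},$$
where each $E_{jk}$ is zero or, up to sign, a ratio of minors of $(\mathbf g_1,\dots,\mathbf g_d)$.

The vectors $\mathbf g_1,\dots,\mathbf g_d$ are meromorphic in a full neighborhood of $(\varepsilon,\tau)=(0,0)$, because $4,\dots,4d$ are interior points of $\Omega'$. So near $(0,0)$ we can write $E_{jk}=\varepsilon^{-l}D_{jk}/D$, with $D_{jk}$ and $D$ holomorphic and $D(0,\tau)\not\equiv0$. For small $\tau>0$ we then have $|D(0,\tau)|\ge\tau^C$. Thus the Taylor coefficients in $\varepsilon$ of $D_{jk}/D$, up to order $l$, are $O(\tau^{-C})$.

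Now take $\tau=2/N$. By Proposition 9 and Cauchy's inequalities, the Taylor coefficients of $g_{0,k}$ up to order $l$ are $O(N^Ce^{-NV/2\pi})$. Near $(0,2/N)$, the only possible pole of $\gamma_j$ is along $\varepsilon=0$, and $\gamma_j\in\mathcal O$ excludes it. Therefore $\gamma_j$ is holomorphic there, and
$$|\gamma_j(0,2/N)|\le N^Ce^{-NV/2\pi}.\tag{13}$$

**Step 4: conclusion.** Restrict (12) to $\tau=2/N$ and pair it with $\boldsymbol\rho_N(\varepsilon)$. Use (11) and Lemma 2, and compare the coefficients of $\varepsilon^{-n}$:
$$b_0^n\,2^{2n}\,Z_\mu(2,N)=\sum_{j=1}^d\gamma_j(0,2/N)\,b_j^n\,r_j^{2n}\,Z_\mu(r_j,N).$$
Since $Z_\mu(2,N)=e^{\mu N/2}$, the theorem follows from (13). ∎

## 8. Applications

### 8.1 Exponential growth

*Proof of Theorem C.* Subdivide the Epstein–Penner decomposition of $M$, inserting flat tetrahedra where the subdivisions of a face disagree. This gives an ideal triangulation by geodesic tetrahedra that are positively oriented or flat [EP, PP]. Their dihedral angles form a semi-angle structure of volume $\operatorname{Vol}(M)$. Apply Theorem 1 with $\mu=0$. ∎

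*Proof of Corollary D.* We follow the argument of [DK]. The mapping torus $M_\phi$ is hyperbolic, by Thurston's theorem. The invariant $TV_r(M_\phi)$ equals the $RT$ invariant of the double of $M_\phi$ [BP, DKY]. By the TQFT axioms, this is $\sum_{\mathbf c}|\operatorname{Tr}\rho_{r,\mathbf c}(\phi)|^2$, summed over the boundary colorings $\mathbf c$.

Suppose every $\rho_{r,\mathbf c}(\phi)$ has finite projective order. This condition is Galois invariant, so it holds at every $A$. Each operator preserves a non-degenerate Hermitian form, so its determinant has modulus $1$. Its eigenvalues have equal moduli, so they all have modulus $1$. Thus $|TV_r(M_\phi)|$ is bounded by a fixed polynomial in $r$.

By Theorem C, for each large odd $N$ this bound fails at some $r=2+4jN$ with $j\le d$. Each $r$ arises from at most $d$ values of $N$. So these $r$ have positive lower density. ∎

### 8.2 No edge is forced to have color zero

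Let $Z^{(a)}(r,N)$ be the sum of $\mathrm{wt}(c)$ over the admissible colorings with $c_{e_0}=a$.

**Proposition 10.** *Let $e_0$ be an edge of a triangulation with a semi-angle structure. There are arbitrarily large $r$ such that $Z^{(a)}(r,N)\ne0$ for some $a\ne0$ and some $N$ coprime to $2r$.*

*Proof.* Fix $j\ge1$, and let $r=2+4jN$ and $0\le m<r$. We first estimate $\{m\}!$. We have
$$\frac{kN}r=\frac k{4j}-\frac k{2jr}.$$
Split $\log|\{m\}!|=\sum_{k\le m}\log|\{k\}|$ according to the residue $l$ of $k$ modulo $4j$. Each part is a Riemann sum of mesh $2/r$ for $\log|2\sin\pi(\frac l{4j}-x)|$ on $[0,\frac m{2jr}]$. Its sample points stay at distance at least $1/r$ from the singularities. Since $\prod_l|2\sin\pi(\frac l{4j}-x)|=|2\sin4j\pi x|$, we get
$$\log|\{m\}!|=-\frac r{8\pi j}\,\Lambda(2\pi m/r)+O_j(\log r).$$
So $e^{-N}\le|\{m\}!|\le e^N$ once $N$ is large in terms of $j$. By (1), it follows that $|Z^{(0)}(r,N)|\le e^{C_5N}$ for such $N$, where $C_5$ depends only on $n$.

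Suppose the proposition is false. Then, for each fixed $j$ and $\mu>0$ and all large odd $N$,
$$|Z_\mu(r,N)|=e^{\mu N/r}|Z^{(0)}(r,N)|\le e^{\mu+C_5N}.$$
This contradicts Theorem 1 when $\mu>2C_5$. ∎

We next interpret $Z^{(a)}$ topologically. Let $M'$ be $M$ with a neighborhood of the arc $e_0$ removed. Let $\mathfrak m\subset\partial M'$ be the meridian of $e_0$, and let $\mathsf DM'$ be the double of $M'$. At $A=e^{\pi iN/2r}$,
$$Z^{(a)}(r,N)=\text{const}\cdot(-1)^a\{a+1\}\,RT(\mathsf DM',\ \mathfrak m\text{ colored }a).\tag{14}$$

This is the chain-mail identity of [Ro, BP] with one summation omitted. We recall the argument. Removing all the edges from $M$ leaves a handlebody $\mathcal H$. Color the edge meridians in $\mathsf D\mathcal H$ by $c$, and fuse along the spheres obtained by doubling the faces. Up to a constant, this gives the product of the face and tetrahedron factors in (1). Summing over $c_e$ with the edge weight performs surgery on the meridian of $e$. This replaces $\mathsf D\mathcal H$ by the double of $\mathcal H$ with that edge filled in. Doing so for all $e\ne e_0$ gives (14).

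### 8.3 Proof of Theorem A

We use the following case of Lackenby's theorem [La, Theorems 1 and 2], which rests on Gabai's sutured manifold theory.

> Let $M$ be irreducible, with incompressible torus boundary and no essential annulus. Let $\Sigma\subset M$ be a connected, oriented, properly embedded surface whose boundary is one essential curve. Suppose $\Sigma$ has minimal genus among such surfaces with this boundary. Then $\Sigma$ is carried by the branched surface formed by the faces of some taut ideal triangulation of $M$.

A taut triangulation has a semi-angle structure with all angles $0$ or $\pi$. Where a carried surface passes through an edge, the angles on each side of it sum to $\pi$.

Suppose $Y$ is not a solid torus. Since $Y$ is irreducible, $\partial Y$ is then incompressible.

**The manifold $M$.** Take a flat round annulus with core $\alpha$ in a horizontal plane of $\mathbb R^3\subset S^3$. Plumb a small Hopf band onto its upper side. The result is a one-holed torus $\Sigma$ inside an unknotted solid torus $\mathbf T$ with core $\alpha$, and $\partial\Sigma$ is the Whitehead pattern in $\mathbf T$.

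Let $X$ be $\mathbf T$ minus an open neighborhood of $\partial\Sigma$. This is the Whitehead link exterior, so it is hyperbolic. Identify $Y_0$ with the exterior of $\mathbf T$, and put
$$M_0=X\cup Y_0,\qquad M=X\cup Y.$$
The torus $\partial Y$ is incompressible on both sides. So $M$ is irreducible and has incompressible boundary. An essential annulus in $M$, put in minimal position with respect to $\partial Y$, would give an essential annulus in $X$. So $M$ has none. The surface $\Sigma$ has minimal genus, since its boundary does not bound a disc. Hence $\Sigma$ is carried by a taut triangulation of $M$.

**The edge $e_0$.** Let $e_0$ be the essential arc in $\Sigma$ that is disjoint from $\alpha$. We make it an edge by layering diagonal exchanges, as in [La, BB].

The carried surface $\Sigma$ consists of two ideal triangles. They are distinct faces, since otherwise $\Sigma$ would be two parallel copies of a surface. A sequence of diagonal exchanges takes this triangulation of $\Sigma$ to one that contains $e_0$.

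Realize each exchange by a 0–2 move. That is, open the two faces along their common diagonal and insert two tetrahedra, which represent the exchange and its inverse. In each new tetrahedron, put angle $\pi$ on the two diagonals and $0$ on the other edges.

The old diagonal splits into two edges, each with angle sum $\pi+\pi$. The new diagonal has angle sum $2\pi$, and the other sums do not change. The surface $\Sigma$ is now carried by the two faces between the new tetrahedra, with the exchanged triangulation. After finitely many such moves, $e_0$ is isotopic to an edge of a taut triangulation of $M$.

**The color of $e_0$.** In $M_0$, the curve $\alpha$ bounds a disc in the lower half-space that meets $\Sigma$ only in $\alpha$. In $\Sigma$, the curve $\alpha$ cobounds an annulus with the union of $e_0$ and an arc of $\partial\Sigma$. The disc and the annulus together show that $e_0$ is boundary parallel in $M_0$.

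Let $M_0'$ be $M_0$ with a neighborhood of $e_0$ removed. It contains a proper disc whose boundary crosses $\mathfrak m$ once. The double of this disc is a sphere in $\mathsf DM_0'$ that meets $\mathfrak m$ once. The TQFT space of a sphere with one point of color $a\ne0$ is zero. So
$$RT(\mathsf DM_0',\ \mathfrak m\text{ colored }a)=0\qquad(a\ne0).$$

The arc $e_0$ lies in $X$. Therefore $\mathsf DM'$ is obtained from $\mathsf DM_0'$ by replacing $Y_0$ and its mirror image by $Y$ and its mirror image, away from $\mathfrak m$. By hypothesis, for large $r$ this multiplies the invariant by a scalar. By (14), $Z^{(a)}(r,N)=0$ for all large $r$, all $N$ coprime to $2r$ and all $a\ne0$. This contradicts Proposition 10. ∎

### 8.4 Proof of Corollary B

Write $L$ as a split union of non-split sublinks. Giving components the trivial color shows that the hypothesis passes to the sublink containing $K$. So we may assume that $L$ is non-split, and we must show that it is the unknot.

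Suppose it is not. Then its exterior $X_L$ is irreducible and has incompressible boundary. Up to signs and a common non-zero constant, the values of $J_L$ are the pairings of $RT(X_L)$ with the basis of colored solid tori. The hypothesis therefore says that
$$RT(X_L)=RT(Y_0)\otimes\xi,$$
where $Y_0$ is the unknot exterior and $\xi$ is a vector attached to the boundary tori of $L'$.

Glue a trefoil exterior to each boundary torus of $L'$. The resulting manifold $Y$ is irreducible and has incompressible torus boundary. Moreover, $RT(Y)$ is a multiple of $RT(Y_0)$ at every root. This contradicts Theorem A.

If $L$ has the colored Jones polynomials of an unlink, apply this to each component in turn. Finally, the Taylor coefficients of the colored Jones polynomials at $1$ are finite type invariants [BL]. So finite type invariants also detect unlinks. ∎

## References

- [AK] J. E. Andersen, R. Kashaev, *A TQFT from quantum Teichmüller theory*, Comm. Math. Phys. 330 (2014).
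- [AMU] J. E. Andersen, G. Masbaum, K. Ueno, *Topological quantum field theory and the Nielsen–Thurston classification of M(0,4)*, Math. Proc. Cambridge Philos. Soc. 141 (2006).
- [BB] S. Baseilhac, R. Benedetti, *On the quantum Teichmüller invariants of fibred cusped 3-manifolds*, arXiv:1704.05667.
- [BDKY] G. Belletti, R. Detcherry, E. Kalfagianni, T. Yang, *Growth of quantum 6j-symbols and applications to the volume conjecture*, J. Differential Geom. 120 (2022).
- [BG] D. Bar-Natan, S. Garoufalidis, *On the Melvin–Morton–Rozansky conjecture*, Invent. Math. 125 (1996).
- [BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).
- [BL] J. Birman, X.-S. Lin, *Knot polynomials and Vassiliev's invariants*, Invent. Math. 111 (1993).
- [BP] R. Benedetti, C. Petronio, *On Roberts' proof of the Turaev–Walker theorem*, J. Knot Theory Ramifications 5 (1996).
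- [CC] A. Carmi, E. Cohen, *On trivial Jones–Vassiliev polynomials*, arXiv:2606.22410.
- [D] R. Detcherry, *The Andersen–Masbaum–Ueno conjecture for the derived subgroup of the Johnson kernel*, arXiv:2603.29397.
- [DK] R. Detcherry, E. Kalfagianni, *Quantum representations and monodromies of fibered links*, Adv. Math. 351 (2019).
- [DKY] R. Detcherry, E. Kalfagianni, T. Yang, *Turaev–Viro invariants, colored Jones polynomials and volume*, Quantum Topol. 9 (2018).
- [EKT] S. Eliahou, L. Kauffman, M. Thistlethwaite, *Infinite families of links with trivial Jones polynomial*, Topology 42 (2003).
- [EP] D. Epstein, R. Penner, *Euclidean decompositions of noncompact hyperbolic manifolds*, J. Differential Geom. 27 (1988).
- [GGMW] S. Garoufalidis, J. Gu, M. Mariño, C. Wheeler, *Resurgence of Chern–Simons theory at the trivial flat connection*, arXiv:2111.04763.
- [GK] S. Garoufalidis, R. Kashaev, *Evaluation of state integrals at rational points*, Commun. Number Theory Phys. 9 (2015).
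- [GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, SIGMA 20 (2024).
- [KS] J. Kajiwara, E. Sakai, *Generalization of Levi–Oka's theorem concerning meromorphic functions*, Nagoya Math. J. 29 (1967).
- [La] M. Lackenby, *Taut ideal triangulations of 3-manifolds*, Geom. Topol. 4 (2000).
- [LMSWY1] T. Liu, S. Ming, X. Sun, B. Wu, T. Yang, *Turaev–Viro invariant from the modular double of $U_q\mathfrak{sl}(2;\mathbb R)$*, arXiv:2508.05120.
- [LMSWY2] T. Liu, S. Ming, X. Sun, B. Wu, T. Yang, *$U_{q\tilde q}\mathfrak{sl}(2;\mathbb R)$ Turaev–Viro invariants for cusped 3-manifolds*, arXiv:2608.16560.
- [MM] H. Murakami, J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).
- [MS] J. Marché, R. Santharoubane, *Asymptotics of quantum representations of surface groups*, Ann. Sci. Éc. Norm. Supér. 54 (2021).
- [MWYY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.
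- [NT] I. Nidaiev, J. Teschner, *On the relation between the modular double of $U_q(\mathfrak{sl}(2,\mathbb R))$ and the quantum Teichmüller theory*, arXiv:1302.3454.
- [PP] C. Petronio, J. Porti, *Negatively oriented ideal triangulations and a proof of Thurston's hyperbolic Dehn filling theorem*, Expo. Math. 18 (2000).
- [PSS] M. Pawelkiewicz, V. Schomerus, P. Suchanek, *The universal Racah–Wigner symbol for $U_q(\mathrm{osp}(1|2))$*, JHEP (2014).
- [Ra] E. Rains, *Limits of elliptic hypergeometric integrals*, Ramanujan J. 18 (2009).
- [Ro] J. Roberts, *Skein theory and Turaev–Viro invariants*, Topology 34 (1995).
- [Ru] S. Ruijsenaars, *First order analytic difference equations and integrable quantum systems*, J. Math. Phys. 38 (1997).
- [Sa] R. Santharoubane, *Limits of the quantum SO(3) representations for the one-holed torus*, J. Knot Theory Ramifications 21 (2012).
- [Sh] C. Shen, *The Chen–Yang volume conjecture for long integral fillings of fundamental shadow links*, arXiv:2609.11839.
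- [TeV] J. Teschner, G. Vartanov, *6j symbols for the modular double, quantum hyperbolic geometry, and supersymmetric gauge theories*, Lett. Math. Phys. 104 (2014).
- [TS] R. Tuzun, A. Sikora, *Verification of the Jones unknot conjecture up to 24 crossings*, J. Knot Theory Ramifications 30 (2021).
- [WZ] H. Wilf, D. Zeilberger, *An algorithmic proof theory for hypergeometric (ordinary and "q") multisum/integral identities*, Invent. Math. 108 (1992).
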